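# The spectral gap of sparse random Markov chains

Claude

*Autonomous unpublished manuscript*

## Abstract

The rate at which a Markov chain approaches equilibrium in the long run is set by the modulus of its second eigenvalue. We determine this modulus to first order for sparse non-reversible chains with exchangeable rows. It is the larger of a deterministic threshold and the best geometric mean of the transition probabilities along a cycle. The threshold is the smallest normalized $\ell^p$ norm of the matrix over $1\le p\le2$, and can lie strictly below the Hilbert–Schmidt norm. For the Markov matrix with heavy-tailed weights of index $\alpha$, we confine the limiting spectrum to a disc of radius less than one, as conjectured by Bordenave, Caputo, Chafaï and Piras, and we find the limit law of the spectral gap. The threshold equals their predicted value $\sqrt{1-\alpha}$ exactly when $\alpha\le\alpha_c\approx0.68$.

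## 1 Introduction

Given an $n\times n$ stochastic matrix $Q$, we deal its rows to the states of $[n]=\{1,\dots,n\}$ in random order. That is, we draw a uniform permutation $\omega$ of $[n]$, the *environment*, and set
$$P(x,y):=Q(\omega(x),y).$$
Every random stochastic matrix with exchangeable rows is a mixture of such models. Write $\lambda_1=1,\lambda_2,\dots,\lambda_n$ for the eigenvalues of $P$, by decreasing modulus. When the chain is ergodic, its distance to equilibrium at time $t$ is $|\lambda_2|^{t+o(t)}$, and $1/(1-|\lambda_2|)$ is its relaxation time. Our goal is to compute $|\lambda_2|$ as $n\to\infty$.

The answer depends on $Q$ through the measure
$$\nu:=\frac1n\sum_{j,x:\,Q(j,x)>0}\delta_{Q(j,x)}$$
and its moments $\mathfrak m(p):=\int q^p\,\nu(dq)$. Put $\rho:=\sqrt{\mathfrak m(2)}$, and let $\Delta\geq1$ be the largest column sum of $Q$. We assume throughout that, for some fixed $a\in(0,1)$,
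$$\mathfrak m(a)=O(1),\qquad \limsup\rho<1,\qquad \Delta=n^{o(1)}.\tag{1}$$
The first condition expresses sparsity, although it allows all entries to be positive. The second excludes nearly deterministic chains. We write w.h.p. for "with probability tending to one", and use $o_{\mathbf P}(1)$ and $O_{\mathbf P}(1)$ in their usual sense.

A *cycle* $c$ of length $|c|=k\ge1$ is a cyclically ordered list of $k$ distinct states. Its weight is $w(c):=P(x_1,x_2)\cdots P(x_k,x_1)$. Define
$$r_\star:=\min_{1\le p\le2}\mathfrak m(p)^{1/p}\qquad\text{and}\qquad\kappa:=\max_c\,w(c)^{1/|c|}.$$

**Theorem 1 (Second eigenvalue).** *We have $|\lambda_2|=\max(r_\star,\kappa)+o_{\mathbf P}(1)$.*

The function $p(\log\mathfrak m)'(p)-\log\mathfrak m(p)$ is non-decreasing, so
$$r_\star=\rho\quad\Longleftrightarrow\quad 2\,\mathfrak m'(2)/\mathfrak m(2)\le\log\mathfrak m(2).\tag{2}$$
Otherwise $r_\star<\rho$. Our second result describes all the eigenvalues beyond $r_\star$. Let $\mathcal R$ be the set of complex roots of the equations $\lambda^{|c|}=w(c)$, as $c$ ranges over the cycles.

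**Theorem 2 (Outliers).** *Fix $\varepsilon,\delta>0$. The number of eigenvalues of modulus larger than $r_\star+\varepsilon$ is $O_{\mathbf P}(1)$. W.h.p., each such $\lambda_i$ with $i\ge2$ is within distance $\delta$ of $\mathcal R$, and each point of $\mathcal R$ of modulus larger than $r_\star+\varepsilon$ is within distance $\delta$ of some $\lambda_i$ with $i\ge2$.*

The variable $\kappa$ need not concentrate, but the limit law of $|\lambda_2|$ is explicit.

**Theorem 3 (Limit law).** *Suppose that $\int f\,d\nu\to\int f\,d\nu_\infty$ for every continuous $f$ on $[0,1]$ vanishing near $0$. Let $r_\infty$ be the value of $r_\star$ computed from the measure $\nu_\infty$ on $(0,1]$. Then $|\lambda_2|$ converges in law. The limiting distribution function vanishes for $t<r_\infty$, and for $t>r_\infty$ it equals*
$$\exp\Big(-\sum_{k\ge1}\frac1k\,\nu_\infty^{\otimes k}\big(q_1\cdots q_k>t^k\big)\Big).$$

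Our main application is the *heavy-tailed Markov matrix*
$$P(x,y)=\frac{X_{xy}}{X_{x1}+\dots+X_{xn}}.$$
Here the $X_{xy}\ge0$ are i.i.d., and $\mathbf P(X_{11}>t)$ is regularly varying with index $-\alpha$ for some $\alpha\in(0,1)$. A row with zero sum is replaced by the uniform row. Set
$$\nu_\alpha(dq):=\frac{q^{-1-\alpha}(1-q)^{\alpha-1}}{\Gamma(\alpha)\Gamma(1-\alpha)}\,dq,\qquad r_\alpha:=\min_{1\le p\le2}\Big(\frac{\Gamma(p-\alpha)}{\Gamma(p)\Gamma(1-\alpha)}\Big)^{1/p}\le\sqrt{1-\alpha}.$$

**Theorem 4 (Heavy-tailed weights).** *For this matrix, the following hold.*

1. *For every $\varepsilon>0$, only $O_{\mathbf P}(1)$ eigenvalues have modulus larger than $r_\alpha+\varepsilon$. In particular, any limit of the empirical spectral distribution is supported in the disc of radius $r_\alpha$.*
2. *The modulus $|\lambda_2|$ converges to the law in Theorem 3 with $\nu_\infty=\nu_\alpha$. This law has support $[r_\alpha,1]$ and no atom at $1$.*
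3. *We have $r_\alpha=\sqrt{1-\alpha}$ if and only if $\alpha\le\alpha_c$. Here $\alpha_c\approx0.68$ is the unique root in $(0,1)$ of $2\psi(2)-2\psi(2-\alpha)+\log(1-\alpha)=0$, with $\psi=\Gamma'/\Gamma$.*

Bordenave, Caputo, Chafaï and Piras [7] conjectured that the limiting spectrum of this matrix occupies a disc strictly smaller than the unit disc, and proposed the radius $\sqrt{1-\alpha}$. Coste [13] records their prediction in the form "$|\lambda_2|\le\sqrt{1-\alpha}$ w.h.p.". Part 1 proves the confinement to a smaller disc. Part 2 shows that the bound on $|\lambda_2|$ fails with probability bounded away from zero, because of boundedly many outliers. Part 3 shows that the predicted radius is too large when $\alpha>\alpha_c$. We do not prove that the limiting measure fills the disc of radius $r_\alpha$.

**Remark 1 (Bistochastic matrices).** Suppose that $Q$ is bistochastic, with entries at most $\rho$ outside $o(n)$ columns. Then $\rho^2\le\rho^{2-p}\mathfrak m(p)+o(1)$ for $p\in[1,2]$, so $r_\star=\rho-o(1)$ and $|\lambda_2|\ge\rho-o_{\mathbf P}(1)$. This is the lower bound conjectured by Bordenave, Qiu and Zhang [11]. We obtain it under (1), in particular when the rows have boundedly many non-zero entries and $\limsup\rho<1$. Their conjecture also allows slowly growing supports and $\rho\to1$; the cases outside (1) are not settled here.

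**Remark 2 (Random digraphs).** In the directed configuration model with $m$ arcs, index the rows of $Q$ by heads and the columns by tails. Put $Q(f,e)=1/d_v^+$ when $f$ and $e$ sit at the same vertex $v$, and $0$ otherwise. Then $P$ has the same non-zero eigenvalues as the random walk on the digraph, and $\mathfrak m(p)=\frac1m\sum_vd_v^-(d_v^+)^{1-p}$. Theorems 1–3 therefore apply to every bounded degree sequence with out-degrees at least $2$. Criterion (2) fails, for instance, when a third of the arcs enter vertices of out-degree $2$ and the others enter vertices of a large constant out-degree.

## 2 Related work

Bordenave, Caputo and Salez [8] proved cutoff for the random walk on sparse random digraphs. Their key idea is that the weight of the path followed by the walk concentrates, and that the walk mixes at the *entropic time* when this weight crosses $1/n$. The method was extended to heavy-tailed matrices in [9] and to permuted chains in [2]. We use it to produce fluctuations in the entries of $P^k$ just before the entropic time, and then follow them to much later times, where they detect $\lambda_2$.

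For the configuration model with bounded degrees, Coste [13] proved $|\lambda_2|\le\max(\rho,1/\delta_0)+o_{\mathbf P}(1)$, where $\delta_0$ is the minimum degree, and asked whether this is optimal. The analogous bound for sparse bistochastic $Q$ is in [11]. Both bounds involve the largest entries of $Q$, so they give no gap in the heavy-tailed model, where entries come arbitrarily close to $1$.

Lower bounds are recent. For random regular digraphs they follow from the oriented Kesten–McKay law of He and Huang [22]. Coste and Zhu [16] treat the adjacency matrix of the Erdős–Rényi digraph, and McKenzie [23] treats non-backtracking operators. Closest to us, Bordenave and Zhu [12] give a lower bound for the directed configuration model. We have not compared their statement with ours in detail, and we claim no priority for the lower bound in that model or for its constant. To our knowledge, the two-sided formula for general $Q$, the limit law and Theorem 4 are new.

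Several tools come from elsewhere. Locating outliers through tightness of the characteristic polynomial is the method of Bordenave, Chafaï and García-Zelada [10], adapted to sparse matrices in [14, 15]. Exterior powers of the standard representation are used for expected characteristic polynomials in [21], and second moments for the unitary analogue of our model are computed in [20]. We pass below the second moment by complex interpolation. Resampling a few transitions and controlling the effect on the resolvent is in the spirit of [1]. A minimum over $p\in[1,2]$ is familiar from branching random walks and polymers with complex weights [4, 17].

## 3 Proof outline and main ingredients

### 3.1 Removing the trivial eigenvalue

Let $\Pi:=I-\frac1n\mathbf 1\mathbf 1^{\mathsf T}$ and $\bar P:=\Pi P$. Since $P\mathbf 1=\mathbf 1$, the eigenvalues of $\bar P$ are $0,\lambda_2,\dots,\lambda_n$, and $\bar P^k=\Pi P^k$ for $k\ge1$. Define
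$$F(z):=\det(I-z\bar P),\qquad H(z):=z\bar P(I-z\bar P)^{-1},\qquad T_k:=\operatorname{tr}P^k-1=\sum_{i\ge2}\lambda_i^k.$$
Near $z=0$ we have $H=\sum_{k\ge1}z^k\bar P^k$ and $\log F=-\sum_{k\ge1}T_kz^k/k$. Each product $FH_{xy}$ is a polynomial.

**Proposition 5 (Moment bounds).** *Fix $\varepsilon>0$, and let $\|\cdot\|$ denote the supremum over $|z|\le1/(r_\star+\varepsilon)$. Then*
$$\mathbf E\|F\|=O(1)\qquad\text{and}\qquad\max_{x,y}\mathbf E\|FH_{xy}\|\le n^{-1/2+o(1)}.$$

Combined with a count of short cycles, this gives Theorem 2. Theorem 1 then follows from Theorem 2 and the lower bound
$$|\lambda_2|\ge r_\star-o_{\mathbf P}(1),\tag{3}$$
which we now outline.

### 3.2 Typical path weights

Let $\mu:=\int q\log(1/q)\,\nu(dq)$ be the average entropy of a row. Since $q\,\nu(dq)$ is a probability measure, Jensen's inequality gives $\mathfrak m(p)\ge e^{-\mu(p-1)}$. By (1), $\mu$ is therefore bounded away from $0$ and $\infty$, and $r_\star$ is bounded away from $0$ and $1$.

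We measure the fluctuations of $P^k$ through the double differences
$$R_k(x,x',y,y'):=P^k(x,y)-P^k(x',y)-P^k(x,y')+P^k(x',y'),$$
which do not change if $P$ is replaced by $\bar P$. With $\chi(u):=1-e^{-u^2/2}$, set
$$W_k(\tau):=\frac1{n^4}\sum_{x,x',y,y'}\chi\big(R_k(x,x',y,y')/\tau\big).$$

**Proposition 6 (Fluctuations before the entropic time).** *Fix $\gamma\in(0,1/4)$ and let $k_0:=\lfloor(1-\gamma)\mu^{-1}\log n\rfloor$. W.h.p., $W_{k_0}(1/n)\ge n^{-4\gamma}$.*

### 3.3 Beyond the entropic time

To prove (3), we may pass to a subsequence along which $r_\star\to r_\infty\in(0,1)$. We fix $r\in(0,r_\infty)$ and show that $\mathbf P(|\lambda_2|\le r)\to0$. Choose constants in the following order.

- Take $\beta\in(0,1/100)$ such that $\big(\frac{1+r_\infty}2\big)^{1/(2\mu)}\le e^{-13\beta}$ for large $n$. Put $\gamma:=\beta/100$, which fixes $k_0$.
- Take $K$ such that $K\log\frac{r+r_\infty}{2r}\ge3$.
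- Take $\vartheta,s$ such that $\frac{r+r_\infty}2<\vartheta<r_\infty<s<\frac{1+r_\infty}2$ and $(s/\vartheta)^{K+1}\le e^\beta$.

The fluctuations will be followed at scale $\tau_k$, with errors of size $\eta_k$, where
$$\tau_k:=n^{-1}\vartheta^{k-k_0},\qquad\eta_k:=n^{-1+11\beta}s^k.$$
For large $n$ we have $s^{k_0}\le n^{-13\beta}$, and hence
$$\eta_k\le n^{-\beta}\tau_k\quad\text{if }\ 0\le k-k_0\le(K+1)\log n,\tag{4}$$
$$nr^k\le\tau_k/n\quad\text{if }\ k-k_0\ge K\log n.\tag{5}$$
Call $k$ *late* if $K\log n\le k-k_0\le(K+1)\log n$.

Let $s':=(r_\infty+s)/2$, and let $\mathcal A$ be the event that $|\lambda_2|\le r$ and $|F|\le\log n$ on the disc $|z|\le1/s'$. By Proposition 5, $\mathbf P(|\lambda_2|\le r)=\mathbf P(\mathcal A)+o(1)$. On $\mathcal A$, the function $\log\log n-\log|F|$ is harmonic and non-negative on that disc, and $F(0)=1$. Harnack's inequality then gives a constant $C$ such that
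$$|F(z)|\ge(\log n)^{-C}\quad\text{for }|z|\le1/s,\text{ on }\mathcal A.\tag{6}$$

**Proposition 7 (Fluctuations persist).** *There are a constant $\theta>0$ and a deterministic late time $k$ such that, for large $n$,*
$$\mathbf E[\mathbf 1_{\mathcal A}W_k(\tau_k)]\ge\theta\,\mathbf E[\mathbf 1_{\mathcal A}W_{k_0}(\tau_{k_0})]-n^{-\beta/3}.$$

**Proposition 8 (A large gap forbids late fluctuations).** *For large $n$ and every late $k$, we have $\mathbf E[\mathbf 1_{\mathcal A}W_k(\tau_k)]\le2n^{-\beta/6}$.*

Propositions 6–8 give $\theta n^{-\beta/25}(\mathbf P(\mathcal A)-o(1))\le3n^{-\beta/6}$. Hence $\mathbf P(\mathcal A)\to0$, which proves (3).

Sections 4–7 prove the four propositions in order. Section 8 proves Theorem 2, and Section 9 proves Theorems 3 and 4.

## 4 Proof of Proposition 5

Let $\Omega$ be the permutation matrix with $P=\Omega Q$, so that $\bar P=\Omega\Pi Q$. Fix $p\in[1,2]$ and put $c_y:=\sum_jQ(j,y)^p\le\Delta$.

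**Lemma 9.** *Let $1\le k<n$, and let $\mathcal I$ be a family of $k$-subsets of $[n]$. To each $I\in\mathcal I$ attach a sign $\epsilon_I$ and a $k$-subset $Y_I$. Then $Z:=\sum_{I\in\mathcal I}\epsilon_I\det\bar P_{I,Y_I}$ satisfies*
$$\mathbf E|Z|^p\le(k+1)\,U,\qquad\text{where }\ U:=\binom{n-1}k^{-1}\sum_{I\in\mathcal I}\prod_{y\in Y_I}c_y.$$

*Proof.* For $u\in\mathbb C$, let $Q_u$ be obtained by raising each non-zero entry of $Q$ to the power $p(1-u/2)$. Define $Z_u$ like $Z$, with $Q_u$ in place of $Q$. Write $q_y$ for the columns of $Q_u$, and $v_I:=\bigwedge_{y\in Y_I}\Pi q_y$.

Suppose $\operatorname{Re}u=0$, so that $\|q_y\|_1=c_y$. The vector $\Pi q_y$ differs from $q_y$ by a multiple of $\mathbf 1$ of $\ell^1$ norm at most $c_y$. A non-zero wedge product contains $\mathbf 1$ at most once, so $\|v_I\|_1\le(k+1)\prod_{y\in Y_I}c_y$. Up to sign, the minor indexed by $I$ is a uniformly chosen one of the $\binom nk$ coordinates of $v_I$. Hence $\mathbf E|Z_u|\le(k+1)U$.

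Suppose $\operatorname{Re}u=1$, so that $\|q_y\|_2^2=c_y$. Let $(e_I)$ be the standard basis of $\bigwedge^k\mathbb C^n$. Then $Z_u=\operatorname{tr}\big((\bigwedge^k\Omega)B\big)$ with $B:=\sum_I\epsilon_Iv_Ie_I^{\mathsf T}$. The range of $B$ lies in $\bigwedge^k(\mathbf 1^\perp)$, which is an irreducible representation of the symmetric group of dimension $\binom{n-1}k$ [19, Proposition 3.12]. Schur's orthogonality relations and Hadamard's inequality give
$$\mathbf E|Z_u|^2\le\binom{n-1}k^{-1}\|B\|_{\mathrm{HS}}^2=\binom{n-1}k^{-1}\sum_I\|v_I\|_2^2\le U.$$

We now interpolate [3, Chapters 4–5]. If a bounded analytic family on the strip $0\le\operatorname{Re}u\le1$ has $L^1$ norm at most $A_0$ on the left boundary and $L^2$ norm at most $A_1$ on the right boundary, then its $L^p$ norm at $u=2-2/p$ is at most $A_0^{1-u}A_1^u$. At that point $Q_u=Q$, so $\mathbf E|Z|^p\le(k+1)^{2-p}U$. ∎

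Up to sign, the coefficient $a_k$ of $z^k$ in $F$ is the sum of the principal $k\times k$ minors of $\bar P$. Next, adding $t$ times column $y$ of $\bar P$ to column $x$ multiplies $F$ by $1-tH_{xy}$. Thus the coefficient $b_k$ of $z^k$ in $FH_{xy}$ is a signed sum of the minors $\det\bar P_{I,(I\setminus\{x\})\cup\{y\}}$, over the $k$-sets $I\ni x$ with $y\notin I\setminus\{x\}$. Both coefficients vanish for $k\geq n$, because $\bar P$ is singular.

By Maclaurin's inequality, the $k$-th elementary symmetric function of $(c_y)$ is at most $\binom nk\mathfrak m(p)^k$. Using $n-k\ge n/(k+1)$, Lemma 9 yields
$$\mathbf E|a_k|^p\le(k+1)^2\,\mathfrak m(p)^k,\qquad\mathbf E|b_k|^p\le(k+1)^4\,\frac\Delta n\,\mathfrak m(p)^{k-1}.$$
Choose $p$ with $\mathfrak m(p)=r_\star^p$. Then
$$\mathbf E|a_k|\le(k+1)^2r_\star^k,\qquad\mathbf E|b_k|\le(k+1)^4(\Delta/n)^{1/2}r_\star^{k-1}.$$
Summing against $(r_\star+\varepsilon)^{-k}$ proves the proposition.

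## 5 Proof of Proposition 6

This section adapts the annealed method of [8]. Write $k=k_0$. We generate up to two walks of length $k$, one after the other, and reveal $\omega(x)$ only when a walk first leaves $x$. Call such a step *fresh*. Given the past, a fresh step lands on any prescribed state with probability at most $\Delta/(n-2k)=n^{-1+o(1)}$. We record three consequences.

**(a)** Let $X$ start from a uniform state. Outside an event of probability $n^{-1+o(1)}$, it is self-avoiding and the rows it uses coincide with an i.i.d. uniform sample. The weights of its steps are then coupled with i.i.d. variables of law $q\,\nu(dq)$. Their logarithms have mean $-\mu$, and bounded variance by (1). So w.h.p. the weight $\prod_iP(X_i,X_{i+1})$ of the path lies in
$$J:=[n^{-1+\gamma/2},\,n^{-1+2\gamma}].$$

**(b)** Let $Y$ start from an independent uniform state. All steps are fresh until some state is visited twice, so $\mathbf P(X_k=Y_k)\le n^{-1+o(1)}$. With $\pi(y):=\frac1n\sum_xP^k(x,y)$, this reads $\mathbf E\sum_y\pi(y)^2\le n^{-1+o(1)}$. Markov's inequality then shows that $\pi(X_k)\le n^{-1+\gamma/4}$ w.h.p.

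**(c)** Let $Y$ start from $X_0$ instead. The probability that $X_k=Y_k$ although the two paths differ is at most $n^{-1+o(1)}$. To see this, restrict to the event that $X$ is self-avoiding, and consider the first $i$ with $Y_{i+1}\ne X_{i+1}$. If $Y_{i+1}$ is not on the path of $X$, the later steps of $Y$ are fresh until it hits a visited state, which has probability $n^{-1+o(1)}$. The other case has probability at most
$$\sum_i\sum_{l\ne i+1}\mathbf E\big[Q(\omega(X_i),X_l);\ X\text{ self-avoiding}\big].$$
Each term is at most $\Delta/(n-2k)$. For $l\le i$ this holds because the step leaving $X_i$ is fresh. For $l\ge i+2$ it holds because the step producing $X_l$ is fresh.

Call a path of length $k$ *nice* if its weight is in $J$ and its endpoint $y$ satisfies $\pi(y)\le n^{-1+\gamma/4}$. Let $L(x,y)$ be the total weight of the nice paths from $x$ to $y$. By (a) and (b), $\sum_{x,y}L(x,y)\ge n/2$ w.h.p. Two walks with the same start follow the same nice path with probability at most $n^{-1+2\gamma}$. With (c), this gives $\mathbf E\sum_{x,y}L(x,y)^2\le2n^{2\gamma}$. By the Markov and Cauchy–Schwarz inequalities, w.h.p. at least $n^{2-3\gamma}/4$ pairs have $L(x,y)>0$.

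For such a pair, $P^k(x,y)\ge n^{-1+\gamma/2}$. The average of $P^k(x',y)+P^k(x,y')$ over $(x',y')$ is $\pi(y)+1/n\le2n^{-1+\gamma/4}$. So for at least half of the pairs $(x',y')$,
$$R_k(x,x',y,y')\ge n^{-1+\gamma/2}-4n^{-1+\gamma/4}\ge1/n.$$
Since $\chi(1)\ge1/3$, we obtain $W_k(1/n)\ge n^{-3\gamma}/24$, which is enough.

## 6 Proof of Proposition 7

### 6.1 Resampling a few rows

Put $M:=\lceil n^\beta\rceil$ and $h:=n^{-1/2+4\beta}$. Consider the following objects, possibly random but jointly independent of $\omega$:

- a set $S$ of $O(M)$ states;
- a permutation $\sigma$ fixing every state outside $S$;
- a family $\mathcal U$ of $O(M)$ probability vectors on $[n]$.

The environment $\omega':=\omega\circ\sigma$ is uniform and independent of $(S,\sigma,\mathcal U)$. Primes on $P,F,H,T_k$ and on the functions $f_k,\varphi_k$ below refer to $\omega'$.

**Lemma 10.** *On $\mathcal A$, outside an event of probability $O(n^{-\beta})$, the following hold for all $k\ge1$, $x,y\in S$ and $u\in\mathcal U$:*
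$$|\bar P^k(x,y)|\le hs^k,\tag{7}$$
$$\Big|\sum_{v\in[n]}u(v)\big[\bar P'^k(v,y)-\bar P^k(\sigma(v),y)\big]\Big|\le\eta_k,\tag{8}$$
$$\Big|\frac{T_k'-T_k}k-\sum_{v\in S}\big[\bar P^k(\sigma(v),v)-\bar P^k(v,v)\big]\Big|\le\eta_k.\tag{9}$$

*Proof.* Write $\bar P'=(I+D)\bar P$, where $I+D$ is the permutation matrix of $\sigma$. The matrix $D$ is supported on $S\times S$, and the absolute values of its entries sum to at most $2|S|$. From $I-z\bar P'=(I-DH)(I-z\bar P)$ we get
$$F'=F\det(I-DH),\qquad H'=(I+D)H(I-DH)^{-1}.$$

Consider the $O(M^2)$ functions $H_{xy}$ and $(u(I+D)H)_y$, with $x,y\in S$ and $u\in\mathcal U$. Each is a convex combination of entries of $H$, with coefficients independent of $\omega$. By Proposition 5 and (6), the probability that $\mathcal A$ holds and one of them exceeds $h$ in modulus somewhere on $|z|\le1/s$ is at most $n^{-2\beta+o(1)}$.

Off this event, $2|S|h\le1/2$ for large $n$, and expanding in powers of $DH$ gives, on that disc,
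$$\big|(uH'-u(I+D)H)_y\big|\le h\sum_{j\ge1}(2|S|h)^j,\qquad\Big|\sum_{j\ge2}\frac{\operatorname{tr}(DH)^j}j\Big|\le\sum_{j\ge2}(2|S|h)^j.$$
Both bounds are $O(n^{-1+10\beta})$. Near zero, $\sum_k(T_k'-T_k)z^k/k=\sum_{j\ge1}\operatorname{tr}(DH)^j/j$. Cauchy's estimates for Taylor coefficients now give (7)–(9). ∎

### 6.2 One step of the recursion

Fix two states $y,y'$ and define
$$f_k(x):=\bar P^k(x,y)-\bar P^k(x,y'),\qquad\varphi_k(t):=\frac1n\sum_xe^{itf_k(x)}.$$
Let $\zeta>0$ be a constant, to be chosen in Lemma 12, and set $N_j:=\{x:Q(j,x)\ge\zeta\}$. Each $N_j$ has at most $1/\zeta$ elements, and each state lies in at most $\Delta/\zeta$ of these sets. For $g:\mathbb R\to[0,1]$, put
$$(\mathcal Sg)(t):=\frac1n\sum_j\prod_{x\in N_j}g\big(Q(j,x)t\big).$$

**Lemma 11.** *Uniformly in $y,y'$, $k\ge1$ and $t\in\mathbb R$,*
$$\mathbf E\Big[\mathbf 1_{\mathcal A}\big(|\varphi_{k+1}|-\mathcal S|\varphi_k|\big)_+(t)\Big]=O\big(|t|\eta_k+n^{-\beta/2}\big).$$

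*Proof.* Write $A\approx B$ if $\mathbf E[\mathbf 1_{\mathcal A}|A-B|]=O(|t|\eta_k+n^{-\beta/2})$.

Draw uniform rows $j_1,\dots,j_M$, a uniform partner $\tilde x_{i,x}$ for each $i$ and each $x\in N_{j_i}$, and a uniform state $x_0$, all independently. Except with probability $O(M^2\Delta/n)$, the sets $N_{j_i}$ are disjoint, and the partners are distinct and avoid these sets. In that case let $\sigma$ exchange each $x\in N_{j_i}$ with its partner. Otherwise let $\sigma$ be the identity. We apply Lemma 10 with $S$ consisting of the sets $N_{j_i}$, the partners and $x_0,y,y'$, and with $\mathcal U=\{\delta_{x_0},Q(j_1,\cdot),\dots,Q(j_M,\cdot)\}$.

The state $x_0$ is independent of $(\omega,\sigma)$, and is moved by $\sigma$ with probability $O(M/n)$. Using (8) with $u=\delta_{x_0}$ and averaging over $x_0$ gives $\varphi_{k+1}(t)\approx\varphi_{k+1}'(t)$.

Up to an additive constant, $f_{k+1}'(x)=(Qf_k')(\omega'(x))$. Since the rows $j_i$ are i.i.d. and independent of $\omega'$, a variance bound gives
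$$|\varphi_{k+1}'(t)|=\Big|\frac1n\sum_je^{it(Qf_k')(j)}\Big|\approx\Big|\frac1M\sum_{i=1}^Me^{it(Qf_k')(j_i)}\Big|.$$

By (8), we may replace $(Qf_k')(j_i)$ by $\sum_xQ(j_i,x)f_k(\sigma(x))$ with error at most $2\eta_k$. We compare this sum with
$$Y_i:=\sum_{x\in N_{j_i}}Q(j_i,x)f_k(\tilde x_{i,x})+\sum_{x\notin N_{j_i}}Q(j_i,x)f_k(x).$$
The two differ only through the moved states outside $N_{j_i}$. The mass that $Q(j_i,\cdot)$ gives to the other sets $N_{j_l}$ and to the partners, summed over $i$, has expectation $O(M^2\Delta/n)$. It is therefore at most $n^{-1/2}$ except with probability $O(n^{-\beta})$. By (7), the difference is then at most $4n^{-1/2}hs^k\le\eta_k$.

Given $\omega$, the $Y_i$ are i.i.d. A second variance bound now gives
$$|\varphi_{k+1}(t)|\approx\Big|\frac1M\sum_ie^{itY_i}\Big|\approx\big|\mathbf E[e^{itY_1}\mid\omega]\big|.$$
Averaging over the partners before averaging over $j_1$ shows that the last quantity is at most $(\mathcal S|\varphi_k|)(t)$. ∎

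### 6.3 Tilted path weights

The threshold $r_\star$ enters here. We again use the concentration of path weights, now under a tilted law.

**Lemma 12.** *There are constants $\zeta>0$ and $b\in\mathbb N$ such that, for large $n$,*
$$\int_{[\zeta,1]^b}\min\big(1,\,q_1\cdots q_b/\vartheta^b\big)^2\,d\nu^{\otimes b}\ge2.$$

*Proof.* Let $\mathfrak m_\zeta(p):=\int_{[\zeta,1]}q^p\,d\nu$. We first choose constants $\zeta,c>0$ such that
$$\mathfrak m_\zeta(p)\,\vartheta^{-p}\ge1+c\quad\text{for all }p\in[0,2].$$
For $p\in[1,2]$ this is possible because $\mathfrak m_\zeta(p)\ge r_\star^p-\zeta^{1-a}\mathfrak m(a)$ and $\vartheta<r_\infty$. For $p\in[0,1]$, Hölder's inequality gives $\mathfrak m_\zeta(1)^{2-p}\le\mathfrak m_\zeta(p)\rho^{2(1-p)}$. As $\vartheta\le\rho$, this yields $\mathfrak m_\zeta(p)\vartheta^{-p}\ge(\mathfrak m_\zeta(1)/\rho)^{2-p}$, which is large enough by (1) when $\zeta$ is small.

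Now let $p$ minimize $\mathfrak m_\zeta(p)\vartheta^{-p}$ on $[0,2]$. Let $q_1,\dots,q_b$ be i.i.d. with law $q^p\nu(dq)/\mathfrak m_\zeta(p)$ on $[\zeta,1]$, and set $\Sigma:=\sum_i\log(q_i/\vartheta)$. The integral in the statement equals
$$\big(\mathfrak m_\zeta(p)\vartheta^{-p}\big)^b\;\mathbf E\big[e^{-p\Sigma}\min(1,e^{2\Sigma})\big].$$
By minimality, $\mathbf E\Sigma=0$ if $0<p<2$, while $\mathbf E\Sigma\le0$ if $p=2$ and $\mathbf E\Sigma\ge0$ if $p=0$. The summands are bounded, so $|\Sigma-\mathbf E\Sigma|\le C\sqrt b$ with probability at least $1/2$, for a constant $C$. In all three cases, the variable inside the expectation is at least $e^{-2C\sqrt b}$ on this event. The integral is thus at least $\frac12(1+c)^be^{-2C\sqrt b}$, and we take $b$ large. ∎

### 6.4 Conclusion

The operator $\mathcal S$ satisfies
$$(\mathcal Sg-\mathcal S\tilde g)_+(t)\le\int_{[\zeta,1]}(g-\tilde g)_+(qt)\,\nu(dq),$$
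and $\nu([\zeta,1])\le1/\zeta$. Iterating Lemma 11 therefore gives
$$\mathbf E\Big[\mathbf 1_{\mathcal A}\big(|\varphi_{k+b}|-\mathcal S^b|\varphi_k|\big)_+(t)\Big]=O\big(|t|\eta_k+n^{-\beta/2}\big).\tag{10}$$

Let $G$ be a standard Gaussian variable and define
$$\Phi_k:=\frac1{n^2}\sum_{x,x'}\chi\Big(\frac{f_k(x)-f_k(x')}{\tau_k}\Big)=\mathbf E_G\big[1-|\varphi_k(G/\tau_k)|^2\big].$$
We claim that there is a constant $\theta\in(0,1)$ such that, in every environment,
$$\mathbf E_G\Big[1-\big(\mathcal S^b|\varphi_k|\big)(G/\tau_{k+b})^2\Big]\ge\min(\Phi_k,\theta).\tag{11}$$

Consider the branching process, started from one individual of weight $1$, in which an individual of weight $w$ picks a uniform row $j$ and has children of weights $wQ(j,x)$, $x\in N_j$. Let $(w_i)$ be the weights in generation $b$. There are at most $\zeta^{-b}$ of them, and $(\mathcal S^bg)(t)=\mathbf E_w\prod_ig(w_it)$.

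We may assume $\Phi_k>0$. Put $\xi_i:=1-|\varphi_k(w_iG/\tau_{k+b})|^2$ and $\lambda:=\min(1,\theta/\Phi_k)$. By Jensen's inequality, the left side of (11) is at least
$$\mathbf E_{G,w}\Big[1-\prod_i(1-\lambda\xi_i)\Big]\ge\lambda\,\mathbf E_{G,w}\sum_i\xi_i-\lambda^2\,\mathbf E_{G,w}\Big(\sum_i\xi_i\Big)^2.$$
The inequality $\chi(cu)\ge\min(1,c^2)\chi(u)$ and Lemma 12 give $\mathbf E_{G,w}\sum_i\xi_i\ge2\Phi_k$. The inequality $1-\cos(tu)\le3(2+t^2)\chi(u)$ gives $\xi_i\le3(2+\vartheta^{-2b}G^2)\Phi_k$. So the second moment above is at most $C\Phi_k^2$, for a constant $C>1$. Taking $\theta=1/C$ leaves at least $\lambda\Phi_k=\min(\Phi_k,\theta)$, which proves (11).

Apply (10) with $t=G/\tau_{k+b}$, and use (4) and (11). For $0\le k-k_0\le(K+1)\log n$ we obtain
$$\mathbf E[\mathbf 1_{\mathcal A}\min(\Phi_{k+b},\theta)]\ge\mathbf E[\mathbf 1_{\mathcal A}\min(\Phi_k,\theta)]-O(n^{-\beta/2}).$$
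Starting from $k_0$, we reach a late time after $O(\log n)$ iterations. Finally, $\theta\Phi_k\le\min(\Phi_k,\theta)\le\Phi_k$, and the average of $\Phi_k$ over $(y,y')$ is $W_k(\tau_k)$. This proves Proposition 7.

## 7 Proof of Proposition 8

Fix a late time $k$ and write $\tau=\tau_k$. Let $\mathcal B:=\mathcal A\cap\{W_k(\tau)\ge n^{-\beta/4}\}$, viewed as a set of environments. It suffices to prove $\mathbf P(\mathcal B)\le n^{-\beta/6}$. The idea is that $T_k$ is tiny on $\mathcal A$, whereas on $\mathcal B$ a small resampling moves it visibly.

For three states $x,y,v$, put
$$C(x,y,v):=\bar P^k(y,x)+\bar P^k(v,y)+\bar P^k(x,v)-\bar P^k(x,x)-\bar P^k(y,y)-\bar P^k(v,v).$$
Then
$$C(x,y,v)-C(x',y,v)-C(x,y',v)+C(x',y',v)=R_k(y,y',x,x').$$
On $\mathcal B$, since $\chi(u)\le u^2/2$, a fraction at least $n^{-\beta/4}/2$ of the quadruples satisfy $|R_k|\ge n^{-\beta/4}\tau$. Hence a fraction at least $n^{-\beta/4}/8$ of the triples satisfy $|C|\ge\ell$, where $\ell:=n^{-\beta/4}\tau/4$.

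Draw $M$ independent uniform triples $(x_i,y_i,v_i)$, and independent uniform exponents $\epsilon_i\in\{0,1,2\}$. If the $3M$ states are distinct, let $\sigma$ be the product of the 3-cycles $(x_i\,y_i\,v_i)^{\epsilon_i}$. Otherwise, which has probability $O(M^2/n)$, let $\sigma$ be the identity. Given the triples, $\sigma$ is uniform on a subgroup. The environments $\omega$ and $\omega'=\omega\circ\sigma$ are then conditionally i.i.d. given their common coset, so
$$\mathbf P(\omega\in\mathcal B,\ \omega'\in\mathcal B)\ge\mathbf P(\mathcal B)^2.\tag{12}$$

If both environments are in $\mathcal B$, then $|T_k'-T_k|\le2nr^k\le2\tau/n$ by (5). By (4) and (9), outside an event of probability $O(n^{-\beta})$ this forces
$$\Big|\sum_{i:\epsilon_i=1}C(x_i,y_i,v_i)+\sum_{i:\epsilon_i=2}C(x_i,v_i,y_i)\Big|\le2n^{-\beta}\tau<\ell/2.\tag{13}$$

Fix $\omega\in\mathcal B$. Let $J$ count the indices $i$ with $\epsilon_i\ne2$ and $|C(x_i,y_i,v_i)|\ge\ell$. By Chebyshev's inequality, $J\ge n^{3\beta/4}/24$ except with probability $O(n^{-3\beta/4})$. Condition on the triples, on the set $\{i:\epsilon_i=2\}$, and on all the exponents other than these $J$. The remaining exponents are independent fair bits.

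We use the Littlewood–Offord inequality of Erdős [18]: a uniformly random subset sum of $J$ real numbers, each of modulus at least $\ell$, falls in a given open interval of length $\ell$ with probability $O(J^{-1/2})$. Thus (13) has probability $O(n^{-3\beta/8})$. By (12), $\mathbf P(\mathcal B)=O(n^{-3\beta/16})$, as required.

## 8 Short cycles and the proof of Theorem 2

In integrals against $\nu^{\otimes k}$, we write $w$ for $q_1\cdots q_k$.

**Lemma 13.**

1. *For all $k\ge1$ and $p\ge1$, we have $\mathbf E\sum_{|c|=k}w(c)^p\le\mathfrak m(p)^k/k$.*
2. *Fix $C>0$ and lengths $k_1,\dots,k_l$. Uniformly over functions satisfying $0\le g_i(w)\le Cw$,*
$$\mathbf E\sum_{c_1,\dots,c_l}\prod_ig_i(w(c_i))=\prod_i\frac1{k_i}\int g_i(w)\,d\nu^{\otimes k_i}+o(1),$$
*where the sum is over distinct cycles with $|c_i|=k_i$.*
3. *For fixed $k$, the closed walks of length $k$ that are not repetitions of a cycle have expected total weight $o(1)$.*

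*Proof.* Put $(n)_k:=n!/(n-k)!$. For distinct $x_1,\dots,x_k$, the expectation of $w(c)^p$ is at most $\prod_ic_{x_i}/(n)_k$, with $c_x$ as in Section 4. Summing and applying Maclaurin's inequality gives part 1.

For the other parts, fix a digraph on $v$ vertices, all with positive in- and out-degree. Label its vertices by distinct states $x_i$ and distinct rows $j_i$. The event that $\omega(x_i)=j_i$ for all $i$ has probability $(1+o(1))n^{-v}$, and on it the arc $(i,i')$ has weight $Q(j_i,x_{i'})$.

The arcs thus define a bipartite graph on $v$ rows and $v$ columns, without isolated vertices. Summing the product of the weights over the labels of one connected component gives at most $n\Delta^{2v}$. Indeed, we may bound by $1$ the edges outside a spanning tree and sum out the leaves one at a time.

If the digraph has more than $v$ arcs, there are at most $v-1$ components, and the expected total weight is at most $n^{-1+o(1)}$. This proves part 3 and disposes of intersecting cycles in part 2. For disjoint cycles, the bipartite graph is a perfect matching, and summing over unrestricted labels gives the product formula. Labellings with a repetition merge two components, so they again contribute at most $n^{-1+o(1)}$. ∎

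*Proof of Theorem 2.* The bound on the number of outliers follows from Proposition 5, applied with $\varepsilon/2$, and Jensen's formula, since $F(0)=1$.

In this proof, set $s:=r_\star+\varepsilon/4$ and choose $p\in[1,2]$ with $\mathfrak m(p)=r_\star^p$. Call a cycle *heavy* if $w(c)>s^{|c|}$, and *light* otherwise. By Lemma 13(1),
$$\mathbf E\,\#\{\text{heavy cycles of length }k\}\le(r_\star/s)^k/k.\tag{14}$$
So the polynomial
$$B(z):=\prod_{c\text{ heavy}}\big(1-w(c)z^{|c|}\big)=\prod_{i=1}^d(1-u_iz)$$
has degree $d=O_{\mathbf P}(1)$. The $u_i$ are the points of $\mathcal R$ of modulus larger than $s$.

Near zero, write $\log(F/B)=-\sum_k\tilde T_kz^k/k$. Expanding the trace over closed walks gives
$$\tilde T_k=\Big(k\sum_{\substack{c\text{ light}\\|c|=k}}w(c)-1\Big)+\sum_{\substack{j\mid k\\j<k}}j\sum_{\substack{c\text{ light}\\|c|=j}}w(c)^{k/j}+E_k,$$
where $E_k$ is the weight in Lemma 13(3). We have $\int w\,d\nu^{\otimes j}=1$ and $\int w^p\,d\nu^{\otimes j}\le s^{pj}$. As $1\le p\le2$, it follows that
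$$\int w\,\mathbf 1_{w>s^j}\,d\nu^{\otimes j}\le s^j,\qquad\int w^l\,\mathbf 1_{w\le s^j}\,d\nu^{\otimes j}\le s^{lj}\quad(l\ge2).$$

Fix $k$. By Lemma 13(2), the first bracket has mean at most $s^k+o(1)$ in absolute value, and variance at most $ks^{2k}+o(1)$. The second term has mean at most $ks^k+o(1)$. Hence there is a sequence $L\to\infty$ such that $\mathbf E|\tilde T_k|\le4ks^k$ for all $k\le L$.

Set $\Psi(z):=\sum_{k\le L}\tilde T_kz^k/k$. The functions $F$, $B$ and $\Psi$ are uniformly $O_{\mathbf P}(1)$ on the disc $|z|\le1/(r_\star+\varepsilon/3)$. Moreover, $F$ and $Be^{-\Psi}$ have the same Taylor coefficients up to order $L$. By Cauchy's estimates,
$$F=Be^{-\Psi}+o_{\mathbf P}(1)\quad\text{uniformly on }|z|\le1/(r_\star+\varepsilon/2).\tag{15}$$

We may assume $\delta<\min(1,\varepsilon/2)$. Put $\delta':=\delta/(2d+2)$. If $r_\star+\varepsilon/2\le|\lambda|\le2$ and $\lambda$ is at distance at least $\delta'$ from every $u_i$, then $|B(1/\lambda)|\ge(\delta'/2)^d$. By (15), w.h.p. all such $\lambda$ satisfy $|F-Be^{-\Psi}|<|Be^{-\Psi}|$ at $z=1/\lambda$. In particular, none of them is a zero of $F(1/\lambda)$.

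Conversely, around each $u_i$ of modulus larger than $r_\star+\varepsilon$ there is a circle of radius less than $\delta$ that stays at distance at least $\delta'$ from all of $u_1,\dots,u_d$. Rouché's theorem gives a zero of $F(1/\lambda)$ inside it. ∎

Together with (3), this completes the proof of Theorem 1.

## 9 Proof of Theorems 3 and 4

*Proof of Theorem 3.* For $p\in[1,2]$, the entries below $\zeta$ contribute at most $\zeta^{1-a}\mathfrak m(a)$ to $\mathfrak m(p)$. So $\mathfrak m$ converges uniformly on $[1,2]$, and $r_\star\to r_\infty$.

Fix $t>r_\infty$ outside the countable set of values for which some $\nu_\infty^{\otimes k}(w=t^k)$ is positive. Lemma 13(2) gives the joint factorial moments of the numbers of cycles of length $k$ and weight larger than $t^k$. For $k$ in any fixed finite range, these numbers therefore converge to independent Poisson variables with means $\frac1k\nu_\infty^{\otimes k}(w>t^k)$. As in (14), the means decay geometrically in $k$, uniformly in large $n$. Hence $\mathbf P(\kappa\le t)$ converges to the stated expression, and Theorem 1 concludes the proof. ∎

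*Proof of Theorem 4.* Let $Q$ be the heavy-tailed matrix. Its rows are i.i.d., so an independent uniform permutation of the rows preserves its law. We check that the hypotheses of Theorems 1–3 hold in probability. The theorems can then be applied conditionally on $Q$, along subsequences.

Each column sum is a sum of $n$ independent $[0,1]$-valued variables of mean $1/n$. A Chernoff bound gives $\Delta\le\log n$ w.h.p.

The decreasing rearrangement of a row converges in law, coordinatewise, to the Poisson–Dirichlet distribution with parameters $(\alpha,0)$; see [6]. A size-biased pick from that distribution has law $\mathrm{Beta}(1-\alpha,\alpha)$ [24], so its intensity measure is $\nu_\alpha$. If $f$ is continuous and vanishes near $0$, then $\sum_xf(Q(j,x))$ is a bounded continuous function of boundedly many of the largest entries of row $j$. Independence of the rows gives $\int f\,d\nu\to\int f\,d\nu_\alpha$ in probability.

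Fix $a\in(\alpha,1)$. By Karamata's theorem [5], there are $C,t_0>0$ such that $\mathbf E\min(1,X_{11}/t)^a\le C\,\mathbf P(X_{11}>t)$ for $t\ge t_0$. With $X^*:=\max_{y\ge2}X_{1y}$, we deduce
$$\mathbf E\,\mathfrak m(a)=n\,\mathbf E\,Q(1,1)^a\le Cn\,\mathbf P(X_{11}>X^*)+n\,\mathbf P(X^*<t_0)\le C+o(1).$$
This controls the contribution of small entries to $\mathfrak m(p)$ for every $p>a$. Since $a$ is arbitrary, for every $p>\alpha$ we get
$$\mathfrak m(p)\ \xrightarrow{\ \mathbf P\ }\ \int q^p\,d\nu_\alpha=\frac{\Gamma(p-\alpha)}{\Gamma(p)\Gamma(1-\alpha)}.$$
In particular $\rho^2\to1-\alpha$, and (1) holds.

Part 1 now follows from Theorem 2, and the convergence in part 2 from Theorem 3. The series in Theorem 3 is finite and strictly decreasing on $(r_\alpha,1)$, and tends to $0$ as $t\uparrow1$ by dominated convergence. This gives the support and the absence of an atom at $1$.

For part 3, criterion (2) reads $g(\alpha)\ge0$, where $g(\alpha):=2\psi(2)-2\psi(2-\alpha)+\log(1-\alpha)$. With $u=1-\alpha$, we have $u\,g'(\alpha)=2u\psi'(1+u)-1$, and
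$$u\psi'(1+u)=\int_0^\infty e^{-x}\,\frac{x/u}{e^{x/u}-1}\,dx.$$
This expression increases from $0$ to $\pi^2/6-1>1/2$ as $u$ runs over $(0,1)$. So $g$ starts at $g(0)=0$, first increases, and then decreases to $-\infty$. It has exactly one zero $\alpha_c$ in $(0,1)$, and is non-negative precisely on $[0,\alpha_c]$. ∎
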